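\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\def\rr{{\mathbb R}}
\def\su{\subset}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\Om{\Omega}
\def\phi{\varphi}
\def\lkb{\lesssim}
\def\gkb{\gtrsim}
\def\wh{\widehat}
\def\ti{\widetilde}
\def\gg{\mathfrak{g}}
\def\cale{\mathcal{E}}
\def\Id{\mathrm{Id}}

\begin{document}

\title[Similarity classes of simplices]{Hausdorff dimension and the similarity classes of simplices spanned by a set}
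\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hausdorff dimension, similar simplices, Falconer-type problems}
\subjclass[2020]{28A78, 28A75, 42B10}

\begin{abstract}
We show that if $n \geq 2000$ and $E \su \rr^n$ is a Borel set of Hausdorff dimension greater than $n-1$, then the similarity classes of the $n$-dimensional simplices with vertices in $E$ form a set of positive Lebesgue measure. The bound $n-1$ is sharp. This solves the similar simplex problem of Greenleaf, Iosevich, Liu and Palsson for full-dimensional simplices in high dimensions; their bound was $n-1+1/(n+1)$.

More generally, we prove that hyperplanes are the only obstruction near this threshold: it is enough that $E \setminus H$ has dimension greater than $n-1-1/2000$ for every hyperplane $H$.

As a consequence, we obtain a threshold below $n-1$ for the similarity classes of $(n-1)$-dimensional simplices.
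\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

Falconer \cite{Fa85} asked how large the Hausdorff dimension of a compact set $E \su \rr^n$ has to be in order that its distances form a set of positive measure. He showed that the threshold lies between $n/2$ and $(n+1)/2$, and a proof that it equals $n/2$ is given in the recent preprint \cite{OAI}. The analogous question for the congruence classes of $k$-dimensional simplices with vertices in $E$ was first studied in \cite{EHI} and \cite{GI}.

Greenleaf, Iosevich, Liu and Palsson \cite{GILP} considered the problem for similarity classes as well. Let $2 \leq k \leq n$. How large must $\dim E$ be to guarantee that the similarity classes of the $k$-simplices spanned by $E$ have positive $\big(\binom{k+1}{2}-1\big)$-dimensional measure? They proved that $\dim E > \frac{nk}{k+1}$ is enough. For full-dimensional simplices this reads
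$$\dim E > n-1+\frac{1}{n+1},$$
while a hyperplane spans no such simplex. As far as we know, this gap has not been reduced for any $n \geq 2$.

The hypothesis $\dim E > n-1$ is known to be sufficient for some quantities that carry less information. Shmerkin and Yavicoli \cite{SY} proved that it gives a positive measure of volumes of $n$-simplices. Pham, Shen and Xue \cite{PSX} proved that it gives a positive measure of congruence classes of $(n-1)$-simplices, even with one vertex pinned.

In this paper we close the gap for $n \geq 2000$. Our starting point is the method that H\'era \cite{He} developed for Furstenberg-type sets, extending an argument of Wolff \cite{Wo99}. Before counting tuples of points, she confines them to sets chosen so that every tuple spans a simplex of large volume. By Cramer's rule, such a simplex determines an affine function in a stable way (\cite[Lemmas 3.1 and 5.4]{He}). We also confine the vertices to sets in general position, and we use the resulting rigidity twice. It shows that the measures on the vertices cannot all oscillate in the same direction, which removes the structure coming from parallel hyperplanes (Lemma \ref{pair}). After lifting the simplex to a paraboloid, it also handles the structure coming from concentric spheres (Lemma \ref{cramer}). Most of the work goes into showing that no other structure matters.

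We borrow several further ideas. The use of the similarity group and the basic $L^2$ estimate (Lemma \ref{cut}(a)) go back to \cite{GILP}. We improve this estimate by using the large dimension of representations, in the manner of Sarnak and Xue \cite{SX} and Gowers \cite{Go}. The greedy expansion in Section \ref{struct} is the matching pursuit of \cite{MZ}. Estimating one part of a configuration measure in $L^1$ and the rest in $L^2$ follows Guth, Iosevich, Ou and Wang \cite{GIOW}.

The paper is organized as follows. In Section \ref{mainn} we state the main results and discuss their sharpness, and in Section \ref{lower} we give a corollary for simplices of lower dimension. Section \ref{prep} reduces the problem to an estimate at a single frequency, and Section \ref{main} derives this estimate from three lemmas. These are proved in Sections \ref{struct}, \ref{labels} and \ref{average}. The elementary geometrical lemmas are collected in Section \ref{pure}.

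\subsection{Notation and definitions}

We write $B(x,r)$ for the open ball of center $x$ and radius $r$, $\dim$ for Hausdorff dimension, and $|u \wedge v|$ for the area of the parallelogram spanned by $u$ and $v$. For the basic properties of Hausdorff dimension and for Frostman's lemma, see \cite{Ma95}. The norm of $L^p$ is $\|\cdot\|_p$, and $\|f\|=\|f\|_2$. We put $\wh f(\xi)=\int f(x)e^{-ix\cdot \xi}dx$, and $\psi(D/R)$ denotes the Fourier multiplier with symbol $\psi(\xi/R)$. The notation $a \lkb b$ means that $a \leq Cb$ for a constant $C$; extra dependence of $C$ is shown by a subscript.

\begin{defin}
Let $2 \leq k \leq n$. The \emph{shape} of an affinely independent tuple $x=(x_0,\dots,x_k)$ of points of $\rr^n$ is
$$\si(x)=\left( \frac{|x_i-x_j|}{|x_0-x_1|} \right)_{0 \leq i<j \leq k,\ (i,j) \neq (0,1)} \in \rr^{\binom{k+1}{2}-1}.$$
For $E \su \rr^n$, let $S_k(E)$ be the set of shapes of the affinely independent tuples in $E^{k+1}$.
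\end{defin}

Two labeled simplices are similar if and only if they have the same shape. If $E$ is Borel, then $S_k(E)$ is analytic, hence Lebesgue measurable.

\subsection{The main results and their sharpness}
\label{mainn}

\begin{theorem}
\label{thm1}
Let $n \geq 2000$, and let $E \su \rr^n$ be a Borel set with $\dim E > n-1$. Then $S_n(E)$ has positive Lebesgue measure.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} is sharp, also at the endpoint, since $S_n(H)=\emptyset$ for a hyperplane $H$. We have not tried to optimize the number $2000$, but our argument does need $n$ to be large. The problem remains open for $2 \leq n < 2000$, and in particular for triangles in the plane.
\end{remark}

If hyperplanes are excluded, we can go below $n-1$.

\begin{theorem}
\label{thm2}
Let $n \geq 2000$ and $s=n-1-\frac{1}{2000}$. Suppose that $E \su \rr^n$ is a Borel set such that $\dim (E \setminus H) > s$ for every hyperplane $H$. Then $S_n(E)$ has positive Lebesgue measure.
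\end{theorem}

Theorem \ref{thm2} implies Theorem \ref{thm1}, because removing a hyperplane does not change a dimension greater than $n-1$. It follows in turn from a statement about measures.

\begin{theorem}
\label{thm3}
Let $n$ and $s$ be as in Theorem \ref{thm2}, and let $\mu$ be a finite Borel measure on $\rr^n$ with $\mu(B(x,r)) \leq r^s$ for all $x$ and $r$. Restrict $\mu^{n+1}$ to the affinely independent tuples. Then the image of this measure under $\si$ is absolutely continuous.
\end{theorem}

\begin{proof}[The proof of Theorem \ref{thm2}, assuming Theorem \ref{thm3}]
Let $E^*$ be the set of those $x \in \rr^n$ for which $\dim(E \cap B(x,r))>s$ for every $r>0$. By countable stability, $\dim(E \setminus E^*) \leq s$, so $E^*$ is not contained in a hyperplane. Hence we can choose $a_0,\dots,a_n \in E^*$ one after another, each outside the affine hull of the previous ones. For small $r$, every tuple in $\prod_i B(a_i,r)$ is affinely independent. Frostman's lemma gives nonzero measures $\mu_i$, supported on compact subsets of $E \cap B(a_i,r)$, such that $\mu=\sum_i \mu_i$ satisfies the hypothesis of Theorem \ref{thm3}. The theorem then yields a nonzero absolutely continuous measure carried by $S_n(E)$.
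\end{proof}

The number $s$ in Theorem \ref{thm2} cannot be lowered by $1$.

\begin{proposition}
\label{example}
Let $n \geq 2$ and $t<n-2+\frac{2}{n}$. There is a compact set $E \su \rr^n$ such that $\dim(E \setminus H)>t$ for every hyperplane $H$, and $S_n(E)$ has measure zero.
\end{proposition}

\begin{proof}
Choose $0<\al<1/n$ with $n-2+2\al>t$. If the integers $q_j$ increase fast enough, then
$$A=\{y \in [0,1] : \dist(y,q_j^{-1}\mathbb{Z}) \leq q_j^{-1/\al} \text{ for all } j\}$$
has dimension $\al$, see \cite[Chapter 8]{Fa}. Put $E_0=A \times A \times [0,1]^{n-2}$ and $E=E_0+\{0,2n\}^n$. No hyperplane meets all these translates of $E_0$, so $\dim (E \setminus H) \geq \dim E_0>t$.

Let $N=\binom{n+1}{2}-1$ and $\de=q_j^{-1/\al}$. For $x \in E^{n+1}$ write $x_i-x_0=(y_i,z_i) \in \rr^2 \times \rr^{n-2}$. The vector $(y_1,\dots,y_n)$ is within $O(\de)$ of one of $O(\de^{-2n\al})$ lattice points. An orthogonal transformation of $\rr^{n-2}$ makes $\binom{n-2}{2}$ prescribed coordinates of $(z_1,\dots,z_n)$ vanish, which leaves $n(n-2)-\binom{n-2}{2}=N-2$ coordinates. So for each $c>0$, the shapes of the tuples with $|x_0-x_1| \geq c$ form a set of measure $\lkb_c \de^{N-2n\al-(N-2)}=\de^{2-2n\al}$. Now let $j \to \infty$.
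\end{proof}

\subsection{Results for simplices of lower dimension}
\label{lower}

For the similarity classes of $(n-1)$-simplices, both \cite{GILP} and \cite{PSX} give the threshold $n-1$. We obtain a smaller one, with no assumption about hyperplanes.

\begin{cor}
Let $n \geq 2001$, and let $E \su \rr^n$ be a Borel set with $\dim E>n-1-\frac{1}{2000}$. Then $S_{n-1}(E)$ has positive Lebesgue measure.
\end{cor}

\begin{proof}
If Theorem \ref{thm2} applies, we are done by Fubini's theorem, since $S_{n-1}(E)$ contains a coordinate projection of $S_n(E)$. Otherwise $\dim (E \cap H)=\dim E>n-2$ for some hyperplane $H$, and we apply Theorem \ref{thm1} inside $H$.
\end{proof}

Proposition \ref{example} suggests the following, which would imply Theorem \ref{thm1} in all dimensions.

\begin{conjecture}
Theorem \ref{thm2} holds for every $n \geq 2$ with $s=n-2+\frac{2}{n}$.
\end{conjecture}

\section{The proof of Theorem \ref{thm3}, preparatory tools}
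\label{prep}

Let $n$, $s$ and $\mu$ be as in Theorem \ref{thm3}, and fix an affinely independent tuple $a=(a_0,\dots,a_n)$. By a countable covering argument, it is enough to find $r_0>0$ such that the image of $\mu_0 \times \dots \times \mu_n$ under $\si$ is absolutely continuous, where $\mu_i$ is the restriction of $\mu$ to $B(a_i,r_0)$.

\subsection{General position}

Let $\gg$ be the space of infinitesimal similarities, that is, of the vector fields
$$Z(x)=(v+\la x_i+Xx_i)_{i=0}^n$$
on $(\rr^n)^{n+1}$, where $v \in \rr^n$, $\la \in \rr$, and $X$ is an antisymmetric matrix. Fix a norm on $\gg$. The following lemma is proved in Section \ref{pure}.

\begin{lemma}
\label{pair}
There is $c_0>0$ such that every $\xi \in (\rr^n)^{n+1}$ with $\frac12 \leq \max_i|\xi_i| \leq 2$ satisfies at least one of the following.
\begin{enumerate}[(i)]
\item There is $Z \in \gg$ of norm $1$ with $|\xi \cdot Z(a)| \geq c_0$.
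\item There are $i \neq j$ such that, with $u=a_j-a_i$,
$$|\xi_i \wedge \xi_j| \geq c_0, \qquad |\xi_j \wedge u| \geq c_0, \qquad |(\xi_i+\xi_j) \wedge u| \geq c_0.$$
\end{enumerate}
\end{lemma}

We fix a large number $L$ depending on $n$ and $a$, and then a small number $r_0$ depending on $n$, $a$ and $L$. The finitely many requirements on them will appear in the proofs. Implicit constants may depend on all these data and on fixed cutoff functions, but never on the frequency $R$ introduced below.

\subsection{Reduction to one frequency}

Call a Borel function $\phi$ on $(\rr^n)^{n+1}$ \emph{invariant} if $|\phi| \leq 1$ and $\phi(Tx_0,\dots,Tx_n)=\phi(x)$ for every similarity $T$. For integrable $\ga$ put
$$\|\ga\|_*=\sup \left\{ \left| \int \ga\phi \right| : \phi \text{ is invariant} \right\} \leq \|\ga\|_1.$$
If $\ga$ is supported on affinely independent tuples, this seminorm bounds the total variation of the image of $\ga\,dx$ under $\si$. Differentiating along the flow of $Z \in \gg$, we see that
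\begin{equation}
\label{parts}
\int \phi \dv(GZ)=0 \quad \text{for invariant } \phi \text{ and } G \in C_c^\infty.
\end{equation}

Choose $\chi_i \in C_c^\infty(B(a_i,2r_0))$ equal to $1$ on $B(a_i,r_0)$, and $\vartheta \in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. For dyadic $R \geq 1$ let
$$\ga_R=\bigotimes_{i=0}^n \chi_i \cdot \vartheta(D/R)\mu_i.$$
These smooth functions converge weakly to $\mu_0 \times \dots \times \mu_n$. Their images under $\si$ are absolutely continuous, because $\si$ is a submersion at every affinely independent tuple. So it is enough to prove that $\sum_R \|\ga_R-\ga_{R/2}\|_*<\infty$.

By telescoping and a partition of unity, $\prod_i\vartheta(\xi_i)-\prod_i \vartheta(2\xi_i)$ is a finite sum of products $\prod_i \psi_i(\xi_i)$, where $\psi_i \in C_c^\infty(B(\xi_i^*,r_0))$ and $\frac12 \leq \max_i |\xi_i^*| \leq 2$. Fix one of these products. For a measure $\nu \leq \mu_i$ put
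$$f_i[\nu]=\chi_i \cdot \psi_i(D/R)\nu.$$
We will use the notation
$$K=R^{1/2000}, \qquad \de=1/R, \qquad F=(RK)^{1/2}.$$
Since $n \geq 2000$, we have
\begin{equation}
\label{scales}
R=K^{2000} \leq K^n, \qquad R^{-n/2}F^{n+1} \leq K^{n+1}.
\end{equation}
Theorem \ref{thm3} will follow if we prove that for large $R$,
\begin{equation}
\label{goal}
\| f_0[\mu_0] \otimes \dots \otimes f_n[\mu_n] \|_* \lkb K^{-100}.
\end{equation}

A quantity is \emph{negligible} if it is $\lkb_M R^{-M}$ for every $M$. We say that a function $f$ is \emph{$(i,t)$-localized} if it is supported in $B(a_i,tr_0)$, $\|f\| \lkb F$, and
$$|\wh f(\xi)| \lkb_M (R+|\xi|)^{-M} \quad \text{for all } M, \text{ whenever } |\xi-R\xi_i^*| \geq tr_0R.$$
The assumption on $\mu$ gives $\|f_i[\nu]\|_\infty \lkb R^{n-s}=F^2$ and
\begin{equation}
\label{mass}
\|f_i[\nu]\|_1 \lkb 1, \qquad \int_{B(x,r)}|f_i[\nu]| \lkb r^s \quad (r \geq \de).
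\end{equation}
In particular, $f_i[\nu]$ is $(i,2)$-localized.

We will use non-stationary phase in the following standard form. Let $f$ be $(i,5)$-localized, and let $q$ be a real quadratic polynomial. Suppose that $T \geq 10r_0R$, that $|\nabla q-R\xi_i^*| \geq T$ on $B(a_i,6r_0)$, and that the second derivatives of $q$ are $\lkb T$. Then
\begin{equation}
\label{nonstat}
\left| \int f e^{-iq} \right| \lkb_M T^{-M} \quad \text{for all } M.
\end{equation}
To see this, insert a cutoff, write $f$ by Fourier inversion, and integrate by parts in $x$.

\begin{lemma}
If $\xi^*$ satisfies (i) of Lemma \ref{pair}, then the left hand side of \eqref{goal} is negligible.
\end{lemma}

\begin{proof}
Let $G$ be a smooth cutoff that equals $1$ on $\prod_i B(a_i,2r_0)$ and is supported in $\prod_i B(a_i,3r_0)$. By Fourier inversion, it is enough to show that $\int \phi\, G e^{ix\cdot\xi}dx$ is negligible, uniformly for invariant $\phi$ and $\xi \in \prod_i B(R\xi_i^*,2r_0R)$. For such $\xi$ we have $|\xi \cdot Z(x)| \gkb R$ on the support of $G$. By \eqref{parts} we may integrate by parts along $Z$ any number of times, and each time we gain a factor $R^{-1}$.
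\end{proof}

Thus we can assume that $\xi^*$ satisfies (ii). As $\|\cdot\|_*$ does not depend on the order of the vertices, we can also assume that $(i,j)=(0,1)$ in (ii). Note that then $|\xi_0^*| \gkb 1$ and $|\xi_0^*+\xi_1^*| \gkb 1$.

\subsection{Rotations about a point}

For $o \in \rr^n$ and $m \in SO(n)$ let $U_{o,m}f(x)=f(o+m^{-1}(x-o))$, and let $dm$ be the Haar probability measure. Let $\Pi_{o,l}$ be the orthogonal projection of $L^2(\rr^n)$ onto the functions \emph{of degree $l$ about $o$}, that is, those whose restrictions to the spheres centered at $o$ are spherical harmonics of degree $l$. We recall some standard facts; see \cite[Chapter IV]{SW} for spherical harmonics.

The range of $\Pi_{o,l}$ is a sum of copies of an irreducible representation of $SO(n)$, whose dimension $d_l$ is comparable to $(1+l)^{n-2}$ and whose character $\mathrm{ch}_l$ is real. These representations are pairwise inequivalent, and $\Pi_{o,l}=d_l\int \mathrm{ch}_l(m)U_{o,m}\,dm$. For antisymmetric $X$, the operator $X(x-o)\cdot \nabla$ preserves the range of $\Pi_{o,l}$ and has norm $\lkb l\|X\|$ there. A partial derivative raises the degree by at most $1$. The decomposition into degrees has an analogue for the rotations about a line, with $n-1$ in place of $n$.

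We put
$$\Pi_o=\sum_{l \leq K^{28}}\Pi_{o,l}, \qquad \Om_t=\{o \in \rr^n: t^{-1}L^{-2} \leq |o-a_0| \leq tL^2\},$$
and $d=\min_{i \neq j}|a_i-a_j|$.

\section{The proof of Theorem \ref{thm3}, main argument}
\label{main}

The proof of \eqref{goal} rests on three lemmas. The first says that a product is small unless its factors vary slowly along the spheres about a common center.

\begin{lemma}
\label{structure}
If $g_i$ is $(i,3)$-localized for $i=0,\dots,n$, then
$$\|g_0 \otimes \dots \otimes g_n\|_* \lkb K^{-n/4}+K^{6n+1}\sup_{o \in \Om_1}\prod_{i=1}^n \frac{\|\Pi_o g_i\|}{F}.$$
\end{lemma}

The second splits the measures according to the center that they favor. Put $\varrho=\de K^{236}$.

\begin{lemma}
\label{split}
There are $p \lkb K^{30}$ nonempty sets $O_1,\dots,O_p \su \Om_3$, and decompositions $\mu_i=\sum_{\ell=0}^p \mu_{i,\ell}$ $(i=1,\dots,n)$ into nonnegative measures, with the following properties.
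\begin{enumerate}[(1)]
\item $\diam O_\ell \lkb \de K^{266}$, and $\dist(O_\ell,O_{\ell'})>2\varrho$ for $\ell \neq \ell'$.
\item Let $J \su \{0,\dots,p\}$ and $\mu_{i,J}=\sum_{\ell \in J}\mu_{i,\ell}$. If $o \in \Om_2$, $|o-a_i| \geq d/3$, and $\dist(o,O_\ell) \geq \varrho$ for all $\ell \in J \setminus \{0\}$, then
$$\|\Pi_o f_i[\mu_{i,J}]\| \lkb K^{-15}F.$$
\end{enumerate}
\end{lemma}

The third deals with a single center.

\begin{lemma}
\label{avg}
There is a function $\theta$ on $SO(n)$, with $\int|\theta| \lkb 1$ and supported where $\|m-\Id\| \lkb K^{-268}$, such that for every $o \in \Om_3$ the operator $P_o=\int \theta(m)U_{o,m}\,dm$ has the following properties.
\begin{enumerate}[(1)]
\item If $|o'-o| \leq \de K^{267}$ and $g$ is $(i,2)$-localized, then
$$\|\Pi_{o'}(g-P_og)\| \lkb K^{-10n}F.$$
\item If $g_i=f_i[\nu_i]$ with $\nu_i \leq \mu_i$ $(i=0,\dots,n)$, then
$$\|g_0 \otimes P_og_1 \otimes \dots \otimes P_og_n\|_* \lkb K^{-131}.$$
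\end{enumerate}
\end{lemma}

We postpone the proofs to Sections \ref{struct}, \ref{labels} and \ref{average}, and now deduce \eqref{goal}.

Expand $\mu_1 \times \dots \times \mu_n$ as the sum of the measures $\mu_{1,\ell_1} \times \dots \times \mu_{n,\ell_n}$. There are too many terms to estimate them one by one, so we group them by the median of the labels. Given $(\ell_1,\dots,\ell_n)$, let $\ell$ be the $\lceil n/2 \rceil$-th smallest entry, and let $I_<$, $I_=$, $I_>$ be the sets of those $i$ for which $\ell_i<\ell$, $\ell_i=\ell$, $\ell_i>\ell$, respectively. Then
$$|I_<| \leq n/2, \qquad |I_>| \leq n/2.$$
The tuples of labels with given $(\ell,I_<,I_=,I_>)$ form a product set $J_1 \times \dots \times J_n$, where $J_i$ is $\{\ell':\ell'<\ell\}$, $\{\ell\}$, or $\{\ell':\ell'>\ell\}$. There are $\lkb K^{30}$ such groups. So it is enough to prove for each group that
\begin{equation}
\label{group}
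\|g_0 \otimes \dots \otimes g_n\|_* \lkb K^{-131}, \quad \text{where } g_0=f_0[\mu_0], \ g_i=f_i[\mu_{i,J_i}].
\end{equation}
Observe that for any point $o$, there is at most one $i$ with $|o-a_i|<d/2$.

\subsection{The case when no center has a majority}

Assume that $\ell=0$ or $|I_=| \leq n/2$. Let $o \in \Om_1$. There is at most one $\ell' \geq 1$ with $\dist(o,O_{\ell'})<\varrho$. If there is one, then $\{i:\ell' \in J_i\}$ is one of $I_<$, $I_=$, $I_>$, and by our assumption it has at most $n/2$ elements. Hence (2) of Lemma \ref{split} applies to at least $n/2-1$ indices $i \geq 1$. For the other indices we have $\|\Pi_og_i\| \lkb F$. Lemma \ref{structure} gives
$$\|g_0 \otimes \dots \otimes g_n\|_* \lkb K^{-n/4}+K^{6n+1-15(n/2-1)} \lkb K^{-n/4},$$
which implies \eqref{group}.

\subsection{The case when one center has a majority}

Assume that $\ell \geq 1$ and $|I_=|>n/2$. Fix $o \in O_\ell$. By telescoping, $g_1 \otimes \dots \otimes g_n$ is the sum of $P_og_1 \otimes \dots \otimes P_og_n$ and the $n$ products
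$$h_1 \otimes \dots \otimes h_n=P_og_1 \otimes \dots \otimes P_og_{j-1} \otimes (g_j-P_og_j) \otimes g_{j+1} \otimes \dots \otimes g_n,$$
$j=1,\dots,n$. The first product is handled by (2) of Lemma \ref{avg}. Consider one of the others. Since $\theta$ is supported near the identity, $h_i$ is $(i,3)$-localized. Let $o' \in \Om_1$.

If $|o'-o| \leq \de K^{267}$, then $\|\Pi_{o'}h_j\| \lkb K^{-10n}F$ by (1) of Lemma \ref{avg}.

Suppose that $|o'-o|>\de K^{267}$. Let $m$ be the identity or an element of the support of $\theta$, and put $o''=o+m^{-1}(o'-o)$. Then
$$\|\Pi_{o'}U_{o,m}g_i\|=\|\Pi_{o''}g_i\|.$$
We have $|o''-o'| \lkb K^{-268}$, so $o'' \in \Om_2$. Moreover, $|o''-o|=|o'-o|$, so $\dist(o'',O_\ell) \geq \varrho$. Thus (2) of Lemma \ref{split} shows that $\|\Pi_{o'}h_i\| \lkb K^{-15}F$ for each $i \in I_=$ with $|o'-a_i| \geq d/2$. There are at least $n/2-1$ such indices.

In both cases $\prod_{i \geq 1}\|\Pi_{o'}h_i\|/F \lkb K^{-15(n/2-1)}$, and Lemma \ref{structure} again gives $\|g_0 \otimes h_1 \otimes \dots \otimes h_n\|_* \lkb K^{-n/4}$. This proves \eqref{group}, and with it Theorem \ref{thm3}, subject to the postponed lemmas.

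\section{The proof of Lemma \ref{structure}}
\label{struct}

Fix a constant $A$ such that on $\prod_i B(a_i,5r_0)$ all the distances $|x_i-x_j|$ $(i \neq j)$ and all their ratios lie in $[A^{-1},A]$. In this section we consider only invariant functions $\phi$ that vanish unless all these ratios lie in $[A^{-1},A]$. This does not change the seminorms that we have to estimate.

\subsection{Separating one or two vertices}

Put $\|h\|_-^2=\int(1+|\xi|)^{-n}|\wh h(\xi)|^2d\xi$. For a function $\ga(x_0,x_1)$ put
$$\ga_\xi(u)=\int \ga(x,x+u)e^{-ix\cdot\xi}dx.$$
For $\xi \neq 0$, let $\Pi^\xi$ be the projection of $L^2(\rr^n)$ onto the functions of degree at most $K^3$ about the line $\rr\xi$.

\begin{lemma}
\label{cut}
Let $h$, $\ga$ and $H$ be compactly supported $L^2$ functions, and assume that $H$ vanishes unless $A^{-1} \leq |x_n-x_{n-1}| \leq A$.
\begin{enumerate}[(a)]
\item If $h=h(x_0)$ and $H=H(x_1,\dots,x_n)$, then $\left|\int hH\phi\right| \lkb \|h\|_-\|H\|$.
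\item If $\ga=\ga(x_0,x_1)$ and $H=H(x_2,\dots,x_n)$, then
$$\left|\int \ga H\phi\right|^2 \lkb \|H\|^2\int (1+|\xi|)^{-n}\left(\|\Pi^\xi\ga_\xi\|^2+K^{-3(n-3)}\|\ga_\xi\|^2\right)d\xi.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (b). Put $u=x_1-x_0$, $y=x_n-x_0$ and $w=(x_j-x_n)_{j=2}^{n-1}$. By translation invariance, $\phi=\phi(u,y,w)$. Regard $H$ as a function of $x_n$ and $w$, and let $H_\xi(w)$ be its Fourier transform in $x_n$. With $\phi_\xi(u,w)=\int\phi(u,y,w)e^{iy\cdot\xi}dy$ we have
\begin{equation}
\label{fourier}
\int \ga H\phi=(2\pi)^{-n}\iiint \ga_{-\xi}(u)\,\phi_\xi(u,w)\,H_\xi(w)\,du\,dw\,d\xi.
\end{equation}
For $t \geq 1$ let $W_t=\{w: (tA)^{-1} \leq |x_n-x_{n-1}| \leq tA\}$, and let $N_t(\xi)$ be the $L^2$ norm of $\phi_\xi$ on $\rr^n \times W_t$. The restriction of $\phi$ to $w \in W_2$ is bounded and has bounded support. Hence $N_1 \lkb 1$, and $\int N_2^2 \lkb 1$ by Plancherel's theorem. Invariance gives
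$$\phi_\xi(\la mu,\la mw)=\la^n\phi_{\la m^{-1}\xi}(u,w) \qquad (\la>0, \ m \in SO(n)).$$
Therefore $N_1(\xi) \lkb N_2(\xi')$ whenever $|\xi| \leq |\xi'| \leq 2|\xi|$. Averaging over $\xi'$, we obtain
\begin{equation}
\label{hs}
N_1(\xi)^2 \lkb (1+|\xi|)^{-n}.
\end{equation}

Let $T:L^2(W_1) \to L^2(\rr^n)$ be the operator with kernel $\phi_\xi$. It commutes with the rotations about $\rr\xi$, and so does $TT^*$, whose trace is $N_1(\xi)^2$. On the functions of degree $l$ about $\rr\xi$, every eigenspace of $TT^*$ is a sum of irreducible representations of dimension $\gkb l^{n-3}$. So the eigenvalues there are $\lkb l^{3-n}N_1(\xi)^2$. It follows that
$$\|T\| \leq N_1(\xi), \qquad \|(\Id-\Pi^\xi)T\|^2 \lkb K^{-3(n-3)}N_1(\xi)^2.$$
Now (b) follows from \eqref{fourier}, \eqref{hs} and the Cauchy--Schwarz inequality. For (a), omit the variable $u$ and include $x_1-x_n$ in $w$. The analogues of \eqref{fourier} and \eqref{hs} then give the claim.
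\end{proof}

\subsection{Spherical waves}

Put $e_{\tau,o}(x)=e^{i\tau|x-o|^2}$. We call $(\tau,o)$ \emph{admissible} if $R/L \leq |\tau| \leq LR$ and $o \in \Om_1$. In the next two lemmas, $g_1,\dots,g_n$ are as in Lemma \ref{structure}.

\begin{lemma}
\label{wave}
Let $(\tau,o)$ be admissible, and let $h=b\,e_{\tau,o}$, where $b \in C_c^\infty(B(a_0,4r_0))$ and the derivatives of $b$ of order $M$ are $\lkb_M 1$ for all $M \geq 0$. Then
$$\|h \otimes g_1 \otimes \dots \otimes g_n\|_* \lkb R^{-n/2}F^n\left(K^{-7(n-2)}+\prod_{i=1}^n\frac{\|\Pi_og_i\|}{F}\right).$$
\end{lemma}

\begin{proof}
On $B(a_0,4r_0)$ the gradient of the phase of $e_{\tau,o}$ has size comparable to $R$, so $\|h\|_- \lkb R^{-n/2}$. Applying the spherical Laplacian about $o$ to $h$ only replaces $b$ by another function with the same properties. This Laplacian acts on the range of $\Pi_{o,l}$ as multiplication by $-l(l+n-2)$, and $\Pi_{o,l}$ is a contraction for $\|\cdot\|_-$. Hence
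$$\|\Pi_{o,l}h\|_- \lkb_M (1+l)^{-M}R^{-n/2}.$$

Let $H=g_1 \otimes \dots \otimes g_n$, let $V_m$ denote the action of $U_{o,m}$ on all $n$ variables simultaneously, and let $H_l=d_l\int \mathrm{ch}_l(m)V_mH\,dm$. This is an orthogonal projection of $H$, and $|\mathrm{ch}_l| \leq d_l$, so
$$\|H_l\|^2=\langle H_l,H\rangle \leq d_l^2\int|\langle V_mH,H\rangle|\,dm.$$
As $\phi$ is invariant, $\int (\Pi_{o,l}h)H\phi=\int(\Pi_{o,l}h)H_l\phi$. Rotations preserve $|x_n-x_{n-1}|$, so Lemma \ref{cut}(a) applies to $H_l$. Summing over $l$, we get
\begin{equation}
\label{coeff}
\left|\int hH\phi\right|^2 \lkb R^{-n}\int \prod_{i=1}^n|\langle U_{o,m}g_i,g_i\rangle|\,dm.
\end{equation}
Put $g_i'=g_i-\Pi_og_i$. Then $|\langle U_{o,m}g_i,g_i\rangle| \leq \|\Pi_og_i\|^2+|\langle U_{o,m}g_i',g_i'\rangle|$, and so the integrand in \eqref{coeff} is
$$\lkb \prod_{i=1}^n\|\Pi_og_i\|^2+F^{2n-2}\sum_{i=1}^n|\langle U_{o,m}g_i',g_i'\rangle|.$$
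By the Schur orthogonality relations,
$$\int|\langle U_{o,m}g_i',g_i'\rangle|^2dm \leq \sum_{l>K^{28}}\frac{\|\Pi_{o,l}g_i\|^4}{d_l} \lkb K^{-28(n-2)}F^4.$$
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}
\label{light}
Suppose that $g$ is $(0,5)$-localized, and $|\langle g,e_{\tau,o}\rangle| \leq K^{-5n}F$ for every admissible $(\tau,o)$. Then $\|g \otimes g_1 \otimes \dots \otimes g_n\|_* \lkb K^{-n/4}$.
\end{lemma}

\begin{proof}
Let $R/L \leq |\tau| \leq LR$ and $o \notin \Om_1$. On $B(a_0,6r_0)$ the gradient $2\tau(x-o)$ has length either at most $3R/L$ throughout, or at least $LR$ throughout. If $L$ is large, then $\langle g,e_{\tau,o}\rangle$ is negligible by \eqref{nonstat}. Hence
\begin{equation}
\label{allcenters}
|\langle g,e_{\tau,o}\rangle| \lkb K^{-5n}F \quad \text{for all } o \in \rr^n \text{ and } R/L \leq |\tau| \leq LR.
\end{equation}

Let $\ga=g \otimes g_1$, $u^*=a_1-a_0$ and $\eta^*=\xi_0^*+\xi_1^*$. Each $\ga_\xi$ is supported in $B(u^*,8r_0)$, and the integral of $\|\ga_\xi\|^2$ outside $B^*=B(R\eta^*,9r_0R)$ is negligible. We claim that
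\begin{equation}
\label{lowspin}
\int_{B^*}\|\Pi^\xi\ga_\xi\|^2d\xi \lkb K^{-4n}F^4.
\end{equation}
This implies the lemma. Indeed, $|\xi| \gkb R$ on $B^*$, so Lemma \ref{cut}(b) and \eqref{scales} bound our seminorm by a constant times
$$R^{-n/2}F^{n+1}\left(K^{-2n}+K^{-3(n-3)/2}\right) \lkb K^{-n/4}.$$

To prove \eqref{lowspin}, fix $\xi \in B^*$. Let $u'$ denote the projection of $u$ onto the orthogonal complement of the plane spanned by $\eta^*$ and $u^*$, and identify this complement with $\rr^{n-2}$. Since $|\eta^* \wedge u^*| \geq c_0$ and $r_0$ is small,
$$t(u)=(\xi\cdot u/R,\ |u|^2,\ u')$$
is a coordinate system on $B(u^*,10r_0)$, with bounds independent of $\xi$ and $R$, and its range has diameter less than $1$. For $k=(k_1,k_2,v) \in \mathbb{Z} \times \mathbb{Z} \times \mathbb{Z}^{n-2}$ put
$$c_k(\xi)=\int\ga_\xi(u)e^{-ik\cdot t(u)}du.$$

Let $b$ be a unit vector in the range of $\Pi^\xi$, and let $\chi \in C_c^\infty(B(u^*,10r_0))$ be a fixed function equal to $1$ on $B(u^*,8r_0)$. The last $n-2$ coordinate vector fields are tangent to the orbits of the rotations about $\rr\xi$, and these orbits are spheres of radius $\gkb 1$. So these fields are combinations of infinitesimal rotations with smooth coefficients. Consequently the derivatives of $\chi b$ of order $M$ in the last $n-2$ coordinates have $L^2$ norm $\lkb_M K^{3M}$. In the Fourier series $\chi b=\sum_k b_ke^{ik\cdot t}$ we therefore have $\sum_k|b_k|^2 \lkb 1$, and the terms with $|v|>K^4$ have a sum of negligible $L^2$ norm. Taking the supremum of $|\langle \ga_\xi,b\rangle|$ over $b$, we get
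\begin{equation}
\label{series}
\|\Pi^\xi\ga_\xi\|^2 \lkb_M \sum_{k:\,|v| \leq K^4}|c_k(\xi)|^2+R^{-M}\|\ga_\xi\|^2.
\end{equation}

Write $\al=k_1/R$, $\beta=k_2$ and $u=x_1-x_0$. Then
\begin{equation}
\label{ck}
c_k(\xi)=\iint g(x_0)g_1(x_1)e^{-i(\xi\cdot(x_0+\al u)+\beta|u|^2+v\cdot u)}dx_0\,dx_1.
\end{equation}
The gradient of the phase in $x_1$ is $\al\xi+2\beta u+v$. We claim that its distance from $R\xi_1^*$ is at least $c(R+|k_1|+|k_2|)$, with $c>0$ depending only on $n$ and $a$, unless
\begin{equation}
\label{range}
L^{-1/2} \leq |\al| \leq L^{1/2} \quad \text{and} \quad L^{-1/2}R \leq |\beta| \leq L^{1/2}R.
\end{equation}
When $|\al|+|\beta|/R$ is large, this follows from $|\eta^* \wedge u^*| \geq c_0$. When this sum is bounded and $|\al|<L^{-1/2}$, take the wedge product with $u$ and use $|\xi_1^* \wedge u^*| \geq c_0$. When it is bounded and $|\beta|<L^{-1/2}R$, take the wedge product with $\xi$ and use $|\xi_1^* \wedge \eta^*|=|\xi_0^* \wedge \xi_1^*| \geq c_0$. By \eqref{nonstat}, the terms of \eqref{series} violating \eqref{range} contribute a negligible amount to \eqref{lowspin}. The number of the remaining terms is $\lkb R^2K^{4(n-2)} \leq K^{6n}$.

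Fix one of them, and use \eqref{ck} to define $c_k(\xi)$ for all $\xi \in \rr^n$. Assume first that $\al \neq 1$. With $z=(1-\al)x_0+\al x_1$ we have
$$|u|^2=\frac{|x_0|^2}{\al}+\frac{|x_1|^2}{1-\al}-\frac{|z|^2}{\al(1-\al)}.$$
Put
$$G_0(x)=g(x)e^{-i\beta|x|^2/\al+iv\cdot x}, \qquad G_1(x)=g_1(x)e^{-i\beta|x|^2/(1-\al)-iv\cdot x},$$
and let $G$ be the density of the image of $G_0 \otimes G_1$ under $(x_0,x_1) \mapsto z$. Then $c_k$ is the Fourier transform of $G$ times a function of modulus $1$, and $\wh G(\xi)=\wh G_0((1-\al)\xi)\,\wh G_1(\al\xi)$. By Plancherel's theorem,
$$\|c_k\|=\|\wh G\| \lkb |\al|^{-n/2}\|\wh G_0\|_\infty\|g_1\|.$$
Every value of $|\wh G_0|$ has the form $|\langle g,e_{\tau,o}\rangle|$ with $\tau=\beta/\al$. So \eqref{range} and \eqref{allcenters} give $\|c_k\| \lkb K^{-5n}F^2$. For $\al=1$ the same bound follows by letting $\al \to 1$ and using Fatou's lemma. Summing $\|c_k\|^2$ over the $\lkb K^{6n}$ terms proves \eqref{lowspin}.
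\end{proof}

\subsection{A greedy expansion}

Now we prove Lemma \ref{structure}. Choose smooth functions $\ti\chi$ and $\ti\psi$ with values in $[0,1]$, which equal $1$ on $B(a_0,3r_0)$ and $B(\xi_0^*,3r_0)$, and are supported in the concentric balls of radius $4r_0$. Let $Sf=\ti\chi\cdot\ti\psi(D/R)f$. Then $\|g_0-Sg_0\|$ is negligible, and $\|S^*e_{\tau,o}\| \leq \|\ti\chi\| \leq 1$.

Start with $f=g_0$. As long as there is an admissible $(\tau,o)$ for which $\la=\langle f,S^*e_{\tau,o}\rangle$ satisfies $|\la|>K^{-5n}F$, replace $f$ by $f-\la S^*e_{\tau,o}$. Such a step decreases $\|f\|^2$ by at least $|\la|^2$. So the process stops, and the coefficients $\la_j$ that were used satisfy $\sum_j|\la_j|^2 \lkb F^2$. Hence $\sum_j|\la_j| \lkb K^{5n}F$. With the final $f$,
$$Sg_0=Sf+\sum_j\la_jSS^*e_{\tau_j,o_j}.$$
The function $Sf$ satisfies the assumptions of Lemma \ref{light}. If $\Psi$ is the inverse Fourier transform of $\ti\psi^2$, then $SS^*e_{\tau,o}=b\,e_{\tau,o}$, where
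$$b(x)=\ti\chi(x)\int\Psi(y)\,\ti\chi(x-y/R)\,e^{-2i(\tau/R)y\cdot(x-o)+i\tau|y|^2/R^2}dy.$$
Since $|\tau| \lkb R$, this $b$ satisfies the assumptions of Lemma \ref{wave}. The two lemmas and \eqref{scales} give
$$\|g_0 \otimes \dots \otimes g_n\|_* \lkb K^{-n/4}+K^{5n}K^{n+1}\left(K^{-7(n-2)}+\sup_{o \in \Om_1}\prod_{i=1}^n\frac{\|\Pi_og_i\|}{F}\right),$$
which completes the proof of Lemma \ref{structure}.

\section{The proof of Lemma \ref{split}}
\label{labels}

We will need the following simple fact, proved in Section \ref{pure}.

\begin{lemma}
\label{slab}
Let $e \in S^{n-1}$, $t \in \rr$ and $w,r>0$. The part of $\{\omega \in S^{n-1}:|\omega\cdot e-t| \leq w\}$ lying in a ball of radius $r$ has surface measure $\lkb r^{n-2}w^{1/2}$.
\end{lemma}

Put $r=K^{-28}$, and divide $\rr^n$ into a grid of cubes of side $r$. An \emph{$o$-cell} is the intersection of one of these cubes with a shell $\{j\de \leq |x-o|<(j+1)\de\}$, $j \in \mathbb{Z}$. Fix $i \in \{1,\dots,n\}$. Call $o$ \emph{allowed} if $o \in \Om_3$ and $|o-a_i| \geq d/4$. For allowed $o$, an $o$-cell that meets $B(a_i,r_0)$ can be covered by $\lkb (r/\de)^{n-1}$ balls of radius $\de$. As $\de^s=K\de^{n-1}$, it has $\mu_i$-measure $\lkb Kr^{n-1}$. For $\nu \leq \mu_i$ put
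$$\cale_o(\nu)=r^{1-n}\sum_{C}\nu(C)^2,$$
where $C$ runs over the $o$-cells. The square root of $\cale_o$ is subadditive.

First we relate $\cale_o$ to $\Pi_o$.

\begin{lemma}
\label{energy}
If $o \in \Om_2$, $|o-a_i| \geq d/3$ and $\nu \leq \mu_i$, then
$$\|\Pi_of_i[\nu]\|^2 \lkb R\sup_{|o'-o| \leq K\de}\cale_{o'}(\nu)+1.$$
\end{lemma}

\begin{proof}
Let $A_o$ be the average of $U_{o,m}$ over $\|m-\Id\| \leq cr$. If the constant $c$ is small, then $\|A_of-f\| \leq \|f\|/2$ on the range of $\Pi_o$. Since $A_o$ commutes with $\Pi_o$, we get $\|\Pi_of\| \leq 2\|A_of\| \leq 2\|A_o|f|\|$ for every $f$.

Let $h$ be the convolution of $\nu$ with $\de^{-n}1_{[0,\de)^n}$. Then $\|h\| \lkb F$, and
$$|f_i[\nu]| \lkb_M \sum_{z \in \de\mathbb{Z}^n}(1+|z|/\de)^{-M}h(\cdot-z).$$
The terms with $|z|>K\de$ are negligible in $L^2$, and $\|A_o[h(\cdot-z)]\|=\|A_{o-z}h\|$. So it is enough to show that $\|A_{o'}h\|^2 \lkb R\,\cale_{o'}(\nu)$ for allowed $o'$.

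If $|x-o'|$ is comparable to $1$, then under the rotations defining $A_{o'}$ the point $x$ is distributed on a spherical cap of radius $\lkb r$, with density $\lkb r^{1-n}$. Therefore
$$A_{o'}h(x) \lkb \de^{-1}r^{1-n}\,\nu\left(\{y:|y-x| \lkb r,\ \big||y-o'|-|x-o'|\big| \lkb \de\}\right).$$
The set on the right meets boundedly many $o'$-cells, and each $o'$-cell is met for a set of points $x$ of volume $\lkb \de r^{n-1}$. Squaring and integrating proves the claim.
\end{proof}

The measures $\mu_{i,\ell}$ are constructed by a greedy method. Start with $\nu=\mu_i$, and call a cell $C$ \emph{heavy} if $\nu(C) \geq K^{-29}r^{n-1}$. If there is an allowed $o$ such that the heavy $o$-cells have total $\nu$-measure at least $K^{-30}$, then remove from $\nu$ its restriction to these cells, record $o$ as the center of the removed piece, and repeat. Since $\mu_i$ has mass at most $1$, we stop after at most $K^{30}$ steps. Let $\mu_{i,0}$ be the measure that remains. Considering heavy and other cells separately, we see that for every allowed $o$,
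\begin{equation}
\label{rest}
\cale_o(\mu_{i,0}) \lkb K\cdot K^{-30}+K^{-29} \lkb K^{-29}.
\end{equation}

Next let $o'$ be allowed, and let $\nu'$ be the sum of some removed pieces whose centers are all at distance at least $\varrho/2$ from $o'$. We claim that
\begin{equation}
\label{far}
\cale_{o'}(\nu') \lkb K^{-29}.
\end{equation}
Let $C'$ be an $o'$-cell, and let $C$ be a removed $o$-cell in the same cube, with $|o-o'| \geq \varrho/2$. We have
$$|x-o'|^2=|x-o|^2+2(x-o)\cdot(o-o')+|o-o'|^2.$$
So $C \cap C'$ lies within $\de$ of a sphere about $o$ of radius comparable to $1$, and within a slab of width $\lkb \de/\varrho=K^{-236}$. By Lemma \ref{slab} it can be covered by $\lkb \de^{1-n}r^{n-2}K^{-118}$ balls of radius $\de$. Thus
$$\mu_i(C \cap C') \lkb Kr^{n-2}K^{-118}=K^{-89}r^{n-1}.$$
A cube has $\mu_i$-measure $\lkb r^s \leq Kr^{n-1}$, so $\lkb K^{30}$ cells are removed from it in one step, and $\lkb K^{60}$ cells in all steps together. It follows that $\nu'(C') \lkb K^{-29}r^{n-1}$, which gives \eqref{far}.

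Carry out this construction for $i=1,\dots,n$. Join two of the $\lkb K^{30}$ recorded centers if their distance is at most $2\varrho$, and let $O_1,\dots,O_p$ be the connected components of this graph. Property (1) of Lemma \ref{split} is clear. For $\ell \geq 1$, let $\mu_{i,\ell}$ be the sum of the pieces removed from $\mu_i$ whose centers belong to $O_\ell$. If $o$ and $J$ are as in (2), then every $o'$ with $|o'-o| \leq K\de$ is allowed, and $\dist(o',O_\ell) \geq \varrho/2$ for $\ell \in J \setminus \{0\}$. By \eqref{rest} and \eqref{far}, $\cale_{o'}(\mu_{i,J}) \lkb K^{-29}$. Lemma \ref{energy} now gives $\|\Pi_of_i[\mu_{i,J}]\|^2 \lkb RK^{-29}=K^{-30}F^2$, and Lemma \ref{split} is proved.

\section{The proof of Lemma \ref{avg}}
\label{average}

Put $\Lambda=K^{268}$ and $q=\dim SO(n)$. Let $\theta_0$ be a smooth probability density on $SO(n)$, supported where $\|m-\Id\| \leq 1/\Lambda$, with $\theta_0(m^{-1})=\theta_0(m)$, $\theta_0 \lkb \Lambda^q$ and $|\nabla\theta_0| \lkb \Lambda^{q+1}$. Define
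$$B_o=\int\theta_0(m)U_{o,m}\,dm, \qquad P_o=\Id-(\Id-B_o)^{10n}.$$
Then $P_o=\int\theta(m)U_{o,m}\,dm$, where $\theta$ is a linear combination of convolution powers of $\theta_0$. Hence $\theta$ is supported where $\|m-\Id\| \lkb 1/\Lambda$, and
\begin{equation}
\label{theta}
|\theta| \lkb \Lambda^q, \qquad \int|\theta| \lkb 1, \qquad \int|\nabla\theta| \lkb \Lambda.
\end{equation}
For antisymmetric $X$ write $\mathcal{L}_X=X(x-o)\cdot\nabla$.

\subsection{The proof of (1)}

The projection onto the frequencies $|\xi| \leq 3R$ commutes with all rotations, and it changes $g$ by a negligible amount. As $B_o$ is self-adjoint, it is therefore enough to show that
\begin{equation}
\label{kill}
\|(\Id-B_o)^{10n}f\| \lkb K^{-10n}\|f\|
\end{equation}
whenever $f=\Pi_{o'}f$ and $\wh f$ is supported in $|\xi| \leq 3R$.

We have $\mathcal{L}_X=X(x-o')\cdot\nabla+X(o'-o)\cdot\nabla$. Both terms preserve the condition on the Fourier support, and they raise the degree about $o'$ by at most $1$. On functions with this Fourier support and of degree $\lkb K^{28}$, their norms are $\lkb K^{28}\|X\|$ and $\lkb R|o-o'|\|X\| \leq K^{267}\|X\|$. So if $\|X_j\| \lkb 1/\Lambda$ for all $j$, then
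$$\|\mathcal{L}_{X_1}\cdots\mathcal{L}_{X_{10n}}f\| \lkb K^{-10n}\|f\|.$$
For $m$ in the support of $\theta_0$ we can write $\Id-U_{o,m}=-\int_0^1e^{t\mathcal{L}_X}\mathcal{L}_X\,dt$ with $\|X\| \lkb 1/\Lambda$. In a product of such expressions, the unitary operators $e^{t\mathcal{L}_X}$ can be moved to the left, which only conjugates the matrices by rotations. This proves \eqref{kill}.

\subsection{The proof of (2)}

For $x \in \prod_iB(a_i,3r_0)$ put $y_i=x_i-o$, and let $Q(x)$ be the determinant of the $(n+1)\times(n+1)$ matrix with rows $(y_i,|y_i|^2)$. It vanishes exactly when $o$ lies on the sphere circumscribed about $x$. The next lemma is proved in Section \ref{pure}.

\begin{lemma}
\label{cramer}
Let $o \in \Om_3$.
\begin{enumerate}[(a)]
\item There is an index $j \geq 1$ such that $Q(x)=C\cdot y_j+C'|y_j|^2$, where $C \in \rr^n$ and $C' \in \rr$ do not depend on $x_j$, and $|C| \gkb 1$.
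\item Let $0<\ep \leq 1/K$, and let $e$ be a unit vector. On the set where $|Q| \geq \ep$ and $|y_i| \geq 1/K$ for $i=1,\dots,n$, we can write
$$(e,0,\dots,0)=\sum_\al c_\al(x)Z_\al(x)+(0,X_1(x)y_1,\dots,X_n(x)y_n),$$
where $(Z_\al)$ is a fixed basis of $\gg$ and the matrices $X_i$ are antisymmetric. The functions $c_\al$ and $X_i$ are smooth, their size is $\lkb K/\ep$, and their gradients are $\lkb K/\ep^2$.
\end{enumerate}
\end{lemma}

Put $\ep=R^{-2/5}=K^{-800}$ and $H=P_og_1 \otimes \dots \otimes P_og_n$. Let $\eta:\rr \to [0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$, and let
$$w(x)=\eta(Q(x)/\ep)\prod_{i=1}^n\eta(K|y_i|).$$
Then $|\nabla w| \lkb 1/\ep$. We estimate $\int g_0H\phi$ by splitting it with the weights $1-w$ and $w$.

Rotations about $o$ preserve $B(o,2/K)$. So by \eqref{mass}, the integral of $|g_0H|$ over the set where $|y_i| \leq 2/K$ for some $i \geq 1$ is $\lkb K^{-s}$. Next take $j$ from Lemma \ref{cramer}(a), and fix the points $x_i$ with $i \neq j$. Let $x_j=o+m(z-o)$, where $|z-o| \geq 1/K$ and $m$ is distributed according to $|\theta(m)|\,dm$. By \eqref{theta}, the direction of $y_j$ is distributed on a cap of radius $\lkb 1/\Lambda$ with density $\lkb \Lambda^{n-1}$. The condition $|Q| \leq 2\ep$ confines this direction to a slab of width $\lkb K\ep$, so by Lemma \ref{slab} it holds with measure $\lkb \Lambda(K\ep)^{1/2}$. Integrating in $z$ against $|g_j|$, and then in the other variables, we conclude that
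\begin{equation}
\label{fold}
\int(1-w)|g_0H| \lkb K^{-s}+\Lambda(K\ep)^{1/2} \lkb K^{-131}.
\end{equation}

The support of $\psi_0$ does not contain the origin, so $\psi_0(\xi)=i\xi\cdot\Phi(\xi)$ for a smooth compactly supported vector field $\Phi$. Consequently
$$g_0=R^{-1}\Big(h_0+\sum_{k=1}^n\partial_kh_k\Big),$$
where the $h_k$ are smooth, supported in $B(a_0,2r_0)$, and $\|h_k\|_1 \lkb 1$. The term with $h_0$ contributes $\lkb R^{-1}$. For $k \geq 1$ put $\Gamma=h_k \otimes H$, and use Lemma \ref{cramer}(b) to rewrite the derivative of $\Gamma$ in the $k$-th coordinate of $x_0$. By \eqref{parts},
$$\left|\int\phi\,wc_\al\,Z_\al\cdot\nabla\Gamma\right|=\left|\int\phi\,\Gamma\dv(wc_\al Z_\al)\right| \lkb K\ep^{-2}.$$
In the remaining terms an infinitesimal rotation about $o$ acts on one of the factors $P_og_i$. It can be moved onto $\theta$, so \eqref{theta} gives $\|\mathcal{L}_XP_og_i\|_1 \lkb \Lambda\|X\|$ for constant $X$. Expanding $X_i(x)$ in a fixed basis, we see that these terms are $\lkb K\ep^{-1}\Lambda$. Altogether
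$$\left|\int w\,g_0H\phi\right| \lkb R^{-1}\left(K\ep^{-2}+K\ep^{-1}\Lambda\right) \lkb K^{-399}.$$
Together with \eqref{fold}, this proves (2) of Lemma \ref{avg}.

\section{The proofs of the geometrical lemmas}
\label{pure}

Let $b_0,\dots,b_n$ be the barycentric coordinates with respect to $a$, that is, the affine functions with $b_i(a_j)=1$ for $i=j$ and $b_i(a_j)=0$ otherwise. Put $v_i=\nabla b_i$. Any $n$ of the vectors $v_i$ form a basis, and a vector is a multiple of $a_j-a_i$ if and only if it is orthogonal to $v_k$ for all $k \neq i,j$.

\begin{proof}[The proof of Lemma \ref{pair}]
By compactness, it is enough to show that every $\xi \neq 0$ satisfies (i) or (ii) with ``$\geq c_0$'' replaced by ``$>0$''. Suppose that both fail.

The failure of (i) means that $\sum_i\xi_i=0$, and that the matrix $T=\sum_i\xi_ia_i^t$ is symmetric and has trace zero. We have $Tv_j=\sum_i\xi_i(b_j(a_i)-b_j(0))=\xi_j$. So the range of $T$ is the span of the vectors $\xi_i$, and the numbers $\zeta_{ij}=\xi_i\cdot v_j=Tv_i\cdot v_j$ satisfy $\zeta_{ij}=\zeta_{ji}$. A nonzero symmetric matrix of trace zero has rank at least $2$. Hence the $\xi_i$ do not all lie on one line through the origin.

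If $\xi_i$ and $\xi_j$ are linearly independent, then at least one of them is not a multiple of $a_j-a_i$. Since (ii) fails for both orders of $i$ and $j$, the sum $\xi_i+\xi_j$ must be a multiple of $a_j-a_i$. That is,
\begin{equation}
\label{rows}
\zeta_{ik}=-\zeta_{jk} \quad \text{for all } k \neq i,j.
\end{equation}

Fix $i$ with $\xi_i \neq 0$, and let $J$ be the nonempty set of those $j$ for which $\xi_j$ is not a multiple of $\xi_i$. We claim that $\xi_j=\xi_k$ for all $j,k \in J$. Let $j \neq k$ and $u=a_k-a_j$. Applying \eqref{rows} to the pairs $\{i,j\}$ and $\{i,k\}$, we get
$$\zeta_{jl}=-\zeta_{il}=\zeta_{kl} \quad (l \neq i,j,k), \qquad \zeta_{ji}=-\zeta_{jk}=\zeta_{ki}.$$
So $\xi_j-\xi_k$ is a multiple of $u$. If $\xi_j$ were a multiple of $u$, then $\zeta_{jl}=0$ for all $l \neq j,k$, and also $\zeta_{jk}=-\zeta_{ji}=0$, which would give $\xi_j=0$. Hence neither $\xi_j$ nor $\xi_j+\xi_k$ is a multiple of $u$. By the previous paragraph, $\xi_j$ and $\xi_k$ are linearly dependent, so $\xi_k=t\xi_j$ for some $t$. Since $(1-t)\xi_j$ is a multiple of $u$, we get $t=1$, as claimed.

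Now $\sum_l\xi_l=0$ shows that $|J|\,\xi_j$ is a multiple of $\xi_i$ for $j \in J$, a contradiction.
\end{proof}

\begin{proof}[The proof of Lemma \ref{slab}]
The function $\arccos$ is H\"older continuous with exponent $1/2$. So on the given set, the angle between $\omega$ and $e$ lies in an interval of length $\lkb w^{1/2}$. Each level set of this angle is an $(n-2)$-sphere, which meets a ball of radius $r$ in $(n-2)$-dimensional measure $\lkb r^{n-2}$. The claim follows from the coarea formula.
\end{proof}

\begin{proof}[The proof of Lemma \ref{cramer}]
Since $o \in \Om_3$ and $r_0$ is small, $|y_0| \gkb 1$ and $|y_i| \lkb 1$ for all $i$.

(a) We have $o-a_0=\sum_{j \geq 1}b_j(o)(a_j-a_0)$, so $|b_j(o)| \gkb 1$ for some $j \geq 1$, with a constant independent of $r_0$. Expand $Q$ along the row $(y_j,|y_j|^2)$ to get $Q=C\cdot y_j+C'|y_j|^2$. Here $|C'|=|\det(y_i)_{i \neq j}|$. For $x=a$ this equals $|b_j(o)|\,|\det(a_i-a_0)_{i \geq 1}|$, so $|C'| \gkb 1$ if $r_0$ is small. A determinant with two equal rows vanishes, so $C\cdot y_0+C'|y_0|^2=0$. Hence $|C| \geq |C'||y_0| \gkb 1$.

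(b) Put $e_0=e$ and $e_i=0$ for $i \geq 1$. The linear system
$$y_i\cdot v+|y_i|^2\la=y_i\cdot e_i \qquad (i=0,\dots,n)$$
for $(v,\la) \in \rr^{n+1}$ has determinant $Q$. By Cramer's rule its solution is smooth in $x$, has size $\lkb 1/\ep$, and has gradient $\lkb 1/\ep^2$. The vector $t_i=e_i-v-\la y_i$ is orthogonal to $y_i$. Therefore $t_i=Y_iy_i$, where
$$Y_i=\frac{t_iy_i^t-y_it_i^t}{|y_i|^2}$$
is antisymmetric. This matrix has size $\lkb K/\ep$ and gradient $\lkb K/\ep^2+K^2/\ep \lkb K/\ep^2$. Finally,
$$(e_i)_{i=0}^n=(v+\la y_i+Y_0y_i)_{i=0}^n+((Y_i-Y_0)y_i)_{i=0}^n.$$
The first term is the value at $x$ of an element of $\gg$ whose coefficients satisfy the required bounds, and in the second we take $X_i=Y_i-Y_0$.
\end{proof}

\end{document}
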